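\documentclass[leqno,11pt]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{quoted}{Theorem}
\renewcommand{\thequoted}{\Alph{quoted}}
\theoremstyle{definition}
\newtheorem*{remarks}{Remarks}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Bcal}{\mathcal{B}}
\newcommand{\Ecal}{\mathcal{E}}
\newcommand{\Ocal}{\mathcal{O}}
\newcommand{\Scal}{\mathcal{S}}
\newcommand{\Ucal}{\mathcal{U}}
\newcommand{\fr}[1]{\mathfrak{#1}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\Sp}{Sp}
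\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\vol}{vol}
\let\leq\leqslant
\let\geq\geqslant

\begin{document}

\begin{center}
{\huge\textbf{The Maaß Space and $K_1$ of\\[0.6ex] Kuga--Sato Varieties}}

\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We attach to a modular unit a paramodular form whose Fourier coefficients lie in a higher Chow group of a Kuga--Sato variety. For quotients of the discriminant function this form belongs to the Maaß space. We deduce that the product of a Heegner cycle of arbitrary weight and level $N$ with a rational number prime to $N$ is torsion, as Beilinson's conjectures predict. A corresponding result holds for the units of Hilbert class fields.
\end{abstract}

\section{Introduction}

Heegner cycles are the counterpart of Heegner points in higher weight. For $k\geq 3$ and a level $N$ they are cycles $Z_N(n,r)$ of codimension $k-1$ on a Kuga--Sato variety $W$ of dimension $2k-3$, and they are defined over $\Q$. The group which they generate has been studied since the eighties. It is known that
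\begin{itemize}
\item they often have infinite order, even modulo algebraic equivalence (Schoen \cite{Sc}, Lilienfeldt \cite{Li}),
\item their heights are central derivatives of $L$-functions (S.~Zhang \cite{Zh}),
\item they are the Fourier coefficients of a Jacobi form of weight $k$ and index $N$ (Du \cite{Du}; for points see \cite{GKZ}, \cite{Bo}), and hence of a form in the Maaß space for the paramodular group (Gritsenko \cite{Gr}).
\end{itemize}
Beilinson's conjectures \cite{Be} also make a prediction about products. Multiplying a cycle $Z$ by a non-zero number $a$ gives a class $\{Z,a\}$ in the higher Chow group $\CH^k(W,1)$. The part of this group which belongs to cusp forms should be an $\operatorname{Ext}^2$ of mixed motives, and should therefore be torsion over a number field. For curves this is Bloch's conjecture that the kernel of the norm on $SK_1$ is torsion (\cite{Bl}, cf.\ \cite{Ra}). For $k\geq 3$ we know of no earlier result on these products.

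In this paper we prove for all $k\geq 3$ and all $N$ that
\[
 \{Z_N(n,r),a\}=0\quad\text{in } \CH^k(W,1)\otimes\Q\qquad\text{for all $a\in\Q^\times$ prime to $N$}
\]
(Theorem \ref{thm:main}). Moreover the product of a CM cycle over a Hilbert class field with any unit of that field has trace zero (Theorem \ref{thm:units}). The Maaß space is the tool. We collect products of CM cycles with values of a modular unit into a paramodular form. The characterization of Heim and Krieg \cite{HK} shows that this form lies in the Maaß space, although one part of it has the wrong sign under the Fricke involution. So that part vanishes, and lowering its level gives the theorem.

The series is a $K_1$-analog of Kudla's generating series \cite{Ku} and of the Yoshida lift \cite{Yo}. Proving modularity through Fourier--Jacobi coefficients is the method of W.~Zhang \cite{ZW} and of Bruinier and Westerholt-Raum \cite{BR}. The unit $\Delta(p\tau)/\Delta(\tau)$ was used in the study of $K_1$ by Mildenhall \cite{Mi} and Flach \cite{Fl}. We rely on two recent preprints, which are quoted as Theorems \ref{thm:AIP} and \ref{thm:Du}. We do not treat primes dividing $N$, and the conjecture for the whole group remains open.

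\section{The Maaß space}

Throughout let $k\geq 3$. For $L\in\N$ let
\[
 \Sigma_L:=\left\{\begin{pmatrix} * & *L & * & * \\ * & * & * & */L \\ * & *L & * & * \\ *L & *L & *L & * \end{pmatrix}\in\Sp_2(\Q);\ *\in\Z\right\}
\]
be the paramodular group. Let $\Scal_k(\Sigma_L)$ be its space of cusp forms, with the Petersson product $\langle\,,\rangle$ given by the integral over a fundamental domain. We write
\[
 f(Z)=\sum_{T>0}\alpha_f(T)\,e^{2\pi i\trace(TZ)},\qquad Z=\begin{pmatrix}\tau&z\\z&\tau'\end{pmatrix},\quad T=\begin{pmatrix}n&r/2\\r/2&mL\end{pmatrix},
\]
and abbreviate $T=(n,r,mL)$. A coefficient is $0$ unless $n,r,m$ are integers. The Maaß space $\Scal_k^*(\Sigma_L)$ is defined by the relations
\begin{equation}\label{eq:maass}
 \alpha_f(n,r,mL)=\sum_{d\mid\gcd(n,r,m)}d^{k-1}\alpha_f(nm/d^2,r/d,L).
\end{equation}
The Fricke involution $f^\sharp(\tau,z,\tau'):=f(L\tau',z,\tau/L)$ is an isometry of $\Scal_k(\Sigma_L)$ which interchanges $n$ and $m$. By \eqref{eq:maass} it is the identity on the Maaß space.

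For a prime $q\nmid L$ define $f^\downarrow$ and $f^\uparrow$ by
\begin{equation}\label{eq:updown}
\begin{split}
 \alpha_{f^\downarrow}(n,r,mLq)&:=\alpha_f(n,r,qmL)+q^{k-1}\alpha_f(n,r/q,mL/q),\\
 \alpha_{f^\uparrow}(n,r,mLq)&:=\alpha_f(qn,r,mL)+q^{k-1}\alpha_f(n/q,r/q,mL).
\end{split}
\end{equation}
Thus $f^\uparrow=((f^\sharp)^\downarrow)^\sharp$, where the outer involution has level $Lq$. Up to a common rescaling these are the operators $\mathcal T_q^\downarrow$ and $\mathcal T_q^\uparrow$ of \cite{HK}. They are also the level raising operators of Roberts and Schmidt \cite{RS}.

\begin{quoted}[{\cite[Lemma 1 and Theorem 1]{HK}}]\label{thm:HK}
If $f\in\Scal_k(\Sigma_L)$ satisfies $f^\downarrow=f^\uparrow$ for all but finitely many primes $q$, then $f\in\Scal_k^*(\Sigma_L)$.
\end{quoted}

\begin{quoted}[Aoki, Ibukiyama, Poor \cite{AIP}]\label{thm:AIP}
Let $f=\sum_{T>0}\alpha(T)e^{2\pi i\trace(TZ)}$ be a formal series with $f^\sharp=\pm f$. Assume that $\sum_{n,r}\alpha(n,r,mL)e^{2\pi i(n\tau+rz)}$ is a Jacobi form of weight $k$ and index $mL$ for every $m$. Then $f$ converges and belongs to $\Scal_k(\Sigma_L)$.
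\end{quoted}

The theorem in \cite{AIP} says that $f$ is a modular form. It is a cusp form because only $T>0$ occur and every one-dimensional cusp of $\Sigma_L$ has a block diagonal representative (cf.\ \cite{PY}).

Next we describe the adjoint of $f\mapsto f^\downarrow$. Put $\Sigma':=\Sigma_L\cap\Sigma_{Lq}$ and
\[
 \Tr g:=\sum_{M:\Sigma'\backslash\Sigma_L}g\underset{k}{\mid}M\in\Scal_k(\Sigma_L)\qquad\text{for } g\in\Scal_k(\Sigma_{Lq}).
\]
Let $\Gamma^\circ(L)\subset SL_2(\Z)$ consist of the matrices whose upper right entry is divisible by $L$. Choose subsets $\Ucal_1,\Ucal_2\subset\Gamma^\circ(L)$ with $q+1$ elements each, such that the $i$-th columns of the matrices in $\Ucal_i$ represent $\Pb^1(\F_q)$. As usual $T[U]:=U^{tr}TU$.

\begin{lemma}\label{lem:trace}
Let $q\nmid L$ be a prime, $f\in\Scal_k(\Sigma_L)$ and $g\in\Scal_k(\Sigma_{Lq})$.
\begin{enumerate}[a)]
\item One has $f^\downarrow\in\Scal_k(\Sigma_{Lq})$ and $q\langle g,f^\downarrow\rangle=\langle\Tr g,f\rangle$.
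\item For $T=(n,r,mL)$ with integers $n,r,m$ one has
\[
 \alpha_{\Tr g}(T)=\sum_{U\in\Ucal_2}\alpha_g(T[U])+q^{2-k}\sum_{U\in\Ucal_1}\alpha_g\bigl(T[U\diag(1,q)]\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Put
\[
 J_L:=\begin{pmatrix}1&0&0&0\\0&0&0&-1/L\\0&0&1&0\\0&L&0&0\end{pmatrix},\quad
 S(b,c):=\begin{pmatrix}1&0&0&b\\0&1&b&c\\0&0&1&0\\0&0&0&1\end{pmatrix},\quad
 R(U):=\begin{pmatrix}U^{-1}&0\\0&U^{tr}\end{pmatrix}.
\]
Note that $J_{Lq}=J_L\diag(1,q,1,1/q)$.

a) The matrices $J_{Lq}$ and $S(0,c/Lq)$, $c\bmod q$, represent $\Sigma'\backslash\Sigma_{Lq}$. We have $f\underset{k}{\mid}J_{Lq}=q^kf(\tau,qz,q^2\tau')$. Hence the sum of the corresponding translates of $f$ is $qf^\downarrow$. Both scalar products now unfold to the product of $g$ and $f$ with respect to $\Sigma'$.

b) The last row modulo $q$ identifies $\Sigma'\backslash\Sigma_L$ with $\Pb^3(\F_q)$. So a set of representatives is
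\[
 R(U),\ \ U\in\Ucal_2,\qquad J_L\,S(b,c/L)\,R(U),\ \ U\in\Ucal_1,\ \ b,c\bmod q.
\]
The matrix $R(U)$ replaces the coefficient of $T$ by that of $T[U]$. Moreover $g\underset{k}{\mid}J_L=q^{-k}g(\tau,z/q,\tau'/q^2)$. After summation over $b$ and $c$ its coefficient at $(n,r,mL)$ is $q^{2-k}\alpha_g(n,qr,q^2mL)$.
\end{proof}

This leads to the criterion which we shall apply.

\begin{corollary}\label{cor:crit}
Let $f\in\Scal_k(\Sigma_L)$. Assume that $g:=f^\downarrow-f^\uparrow$ satisfies $\Tr g=\Tr(g^\sharp)=0$ for every prime $q\nmid L$. Then $f\in\Scal_k^*(\Sigma_L)$.
\end{corollary}

\begin{proof}
Lemma \ref{lem:trace} gives $\langle g,g\rangle=\langle g,f^\downarrow\rangle-\langle g^\sharp,(f^\sharp)^\downarrow\rangle=0$. Now apply Theorem \ref{thm:HK}.
\end{proof}

\section{Heegner cycles}

We work over $\C$, and all Chow groups have complex coefficients. This loses nothing, since extension of the ground field is injective on higher Chow groups modulo torsion. The dual of an isogeny $x$ is $x^\vee$. Endomorphisms are viewed as complex numbers through their action on the tangent space. For $x,y\in\Hom(E_1,E_2)$ put
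\[
 (x,y):=y^\vee x+x^\vee y,\qquad s(x,y):=\frac{y^\vee x-x^\vee y}{i}=\pm\sqrt{4\deg x\deg y-(x,y)^2}.
\]

Let $E$ be an elliptic curve with complex multiplication, and let $\xi\neq0$ be an endomorphism of trace $0$ with graph $\Gamma_\xi$. The \emph{CM class} of $E$ is
\[
 \gamma(E):=(\xi/i)^{2-k}\,\epsilon\bigl(([\Gamma_\xi]-[\Gamma_{-\xi}])^{\times(k-2)}\bigr)\in\CH^{k-2}(E^{2k-4}).
\]
Here $\epsilon$ projects onto the classes which are odd in each factor and alternating under permutations of the factors. By the theorem of the cube $[\Gamma_\xi]-[\Gamma_{-\xi}]$ is additive in $\xi$, so $\gamma(E)$ does not depend on $\xi$. An isogeny $\psi:E\to E'$ satisfies $\psi^*[0]=\deg\psi\cdot[0]$, and therefore
\begin{equation}\label{eq:isog}
 \psi^*\gamma(E')=(\deg\psi)^{k-2}\gamma(E),\qquad \psi_*\gamma(E)=(\deg\psi)^{k-2}\gamma(E').
\end{equation}

Let $Y_N$ be the moduli stack of cyclic isogenies $\nu:E\to E'$ of degree $N$. It lies over $Y_1$ by means of $E$. For any finite étale cover $C$ of $Y_1$, with universal curve $\Ecal_C$, put
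\[
 A(C):=\CH^{k-1}(\Ecal_C^{2k-4}),\qquad B(C):=\CH^k(\Ecal_C^{2k-4},1),
\]
where the power is a fibre power over $C$. These groups are the invariants in the corresponding groups of a Galois cover which is a scheme. So finite pull-back, finite push-forward and the projection formula are available.

For a CM point $P$ of $C$ let $[P]\in A(C)$ be the push-forward of the CM class of the fibre. Under a covering map $[P]$ is pushed forward to the class of the image point. The class $[P]/|\!\Aut P|$ is pulled back to the sum of the corresponding expressions over the points above $P$. The product of $c\in A(C)$ with a unit $u$ on $C$ is written $\{c,u\}\in B(C)$. It is additive in $c$ and takes products of units to sums, and $\{[P],u\}=\{[P],u(P)\}$.

For integers $n,r$ with $D:=r^2-4Nn<0$ the \emph{Heegner cycle} is
\begin{equation}\label{eq:heegner}
 Z_N(n,r):=\sum_{(\nu,x)}\frac{s(x,\nu)^{k-2}}{|\!\Aut(\nu,x)|}\,[\nu]\in A(Y_N).
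\end{equation}
The sum runs over the isomorphism classes of pairs with $\nu\in Y_N$, $x\in\Hom(E,E')$, $\deg x=n$ and $(x,\nu)=r$.

This is the usual definition. Indeed let $\nu:\C/(\Z\tau+\Z)\to\C/(\Z\tau+\Z/N)$, and let $x$ be multiplication by $t=a\tau+b/N$ with $t\tau=c\tau+d/N$. Then $r=b+Nc$, $n=bc-ad$ and $s(x,\nu)=\operatorname{sgn}(a)\sqrt{|D|}$. The point $\tau$ is a root of the binary form $[Na,b-Nc,-d]$. In this way we obtain exactly once every form of discriminant $D$ with first coefficient divisible by $N$ and middle coefficient $\equiv r\bmod 2N$. Thus \eqref{eq:heegner} is, up to a constant, $|D|^{(k-2)/2}$ times the CM cycle over $P_{D,r}+(-1)^kP_{D,-r}$, where $P_{D,r}$ is the Heegner divisor of \cite{GKZ}.

Du's theorem says that the generating series of these cycles is a Chow-valued cusp form of weight $k-\frac12$ at every level. By the theta decomposition \cite[\S5]{EZ} and restriction to the open part, it takes the following form.

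\begin{quoted}[Du \cite{Du}]\label{thm:Du}
For every $N\in\N$ and every linear form $\lambda$ on $A(Y_N)$ the series
\[
 \sum_{4Nn>r^2}\lambda\bigl(Z_N(n,r)\bigr)\,e^{2\pi i(n\tau+rz)}
\]
is a Jacobi cusp form of weight $k$ and index $N$.
\end{quoted}

From now on $N$ is fixed. We need two operators on $A(Y_N)$ and $B(Y_N)$. They are induced by the Fricke and Hecke correspondences together with their universal isogenies. By \eqref{eq:isog} we may normalize them so that
\[
 \iota[\nu]=(-1)^k[\nu^\vee],\qquad t_q[\nu]=[\nu_0]+\dots+[\nu_q]\quad(q\nmid N),
\]
where $\nu_0,\dots,\nu_q$ are the points which are $q$-isogenous to $\nu$. Both operators commute with multiplication by constants $a\in\C^\times$. Let $\Bcal\subset B(Y_N)$ be spanned by all $\{[\nu],a\}$. Then $\iota$ is an involution of $\Bcal$. The map $(\nu,x)\mapsto(\nu^\vee,x^\vee)$ preserves $n,r$ and changes the sign of $s$. Hence
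\begin{equation}\label{eq:iotaZ}
 \iota Z_N(n,r)=Z_N(n,r).
\end{equation}

Finally we pass to the projective variety. Let $W$ be the smooth projective Kuga--Sato variety of dimension $2k-3$ with full level $N'\geq3$, where $N\mid N'$. The pull-backs of the cycles $[\nu]$ are supported on complete fibres, so they define classes on $W$.

\begin{lemma}\label{lem:boundary}
If a linear combination of symbols $\{[\nu],a\}$ vanishes in $B(Y_N)$, then it vanishes in $\CH^k(W,1)$.
\end{lemma}

\begin{proof}
Translations by torsion points act trivially on the CM classes. So the symbols lie in the image of Scholl's projector. By \cite[Theorem 3.1.0]{Sch} this image does not change if $W$ is replaced by the fibre power of the Néron model. The fibres of the latter over the cusps are disjoint unions of tori $\mathbb G_m^{2k-4}$. By localization the kernel of the restriction to the open part comes from the subspaces of $\CH^{k-1}(\mathbb G_m^{2k-4},1)$ on which each of the $2k-4$ inversions acts by $-1$. Such a subspace is isomorphic to $\CH^{3-k}(\operatorname{Spec}\C,5-2k)$, which is zero for $k\geq3$.
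\end{proof}

\section{The generating series}

Let $M\in\N$ and $L:=NM$. A \emph{diagram} consists of isogenies
\[
 E_1\xrightarrow{\ \nu\ }E_1'\xrightarrow{\ y'\ }E_2'\xrightarrow{\ \mu\ }E_2,\qquad x:E_1\to E_2,\qquad \nu\in Y_N,\ \ \mu\in Y_M.
\]
We put $y:=\mu y'\nu$. The \emph{type} of the diagram is the matrix $T$ of the degree form with respect to $x,y$. Thus $T=(n,r,mL)$ with $n=\deg x$, $r=(x,y)$ and $m=\deg y'$. If $T>0$, then $y^\vee x$ is a complex multiplication with given minimal polynomial. So there are only finitely many isomorphism classes of diagrams of type $T$.

For a unit $u$ on $Y_M$ and a linear form $\lambda$ on $\Bcal$ we define
\begin{equation}\label{eq:series}
\begin{split}
 c_u(T)&:=\sum_{\text{diagrams of type }T}\frac{s(x,y)^{k-2}}{|\!\Aut|}\,\{[\nu],u(\mu)\}\in\Bcal,\\
 F_{\lambda,u}(Z)&:=\sum_{T>0}\lambda\bigl(c_u(T)\bigr)\,e^{2\pi i\trace(TZ)}.
\end{split}
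\end{equation}
This formal series is linear in $\lambda$ and satisfies $F_{\lambda,uu'}=F_{\lambda,u}+F_{\lambda,u'}$. For $M=1$ and a constant $a$ we have
\begin{equation}\label{eq:first}
 c_a(n,r,N)=\{Z_N(n,r),a\}.
\end{equation}
Put $u^\vee(\mu):=u(\mu^\vee)$.

\begin{theorem}\label{thm:modular}
The series $F_{\lambda,u}$ belongs to $\Scal_k(\Sigma_L)$, and $F_{\lambda,u}^\sharp=F_{\lambda\circ\iota,\,u^\vee}$.
\end{theorem}

\begin{proof}
To a diagram we assign the diagram
\[
 E_1'\xrightarrow{\ \nu^\vee\ }E_1\xrightarrow{\ x\ }E_2\xrightarrow{\ \mu^\vee\ }E_2',\qquad y':E_1'\to E_2'.
\]
This involution interchanges $n$ and $m$. It replaces $y^\vee x$ by $\nu x^\vee\mu y'$, which as a complex number equals $x^\vee y$. So it preserves $r$ and changes the sign of $s$. This proves the formula for $F_{\lambda,u}^\sharp$ as an identity of formal series.

Now fix $m$ and extend $\lambda$ to $B(Y_N)$. The chains $(\nu,y',\mu)$ with $\deg y'=m$ form a finite étale cover of $Y_1$ by means of $E_1$. Let $C$ be one of its components. On $C$ we have $y=dy_0$ with a fixed $d\in\N$ and a cyclic isogeny $y_0$ of degree $L_0=mL/d^2$. Thus $y_0$ and $\nu$ define finite étale maps $\pi_0:C\to Y_{L_0}$ and $\pi:C\to Y_N$ over $Y_1$, and $u(\mu)$ is a unit on $C$. Define a linear form on $A(Y_{L_0})$ by
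\[
 \lambda_C(c):=\lambda\bigl(\pi_*\{\pi_0^*c,\,u(\mu)\}\bigr).
\]
A diagram of type $(n,r,mL)$ over $C$ is a point of $C$ together with an $x$ such that $\deg x=n$ and $(x,y_0)=r/d$. Moreover $s(x,y)=d\,s(x,y_0)$. So $C$ contributes $d^{k-2}\lambda_C(Z_{L_0}(n,r/d))$ to $\lambda(c_u(n,r,mL))$ if $d\mid r$, and $0$ otherwise.

By Theorem \ref{thm:Du} the contribution of $C$ to the $m$-th Fourier--Jacobi coefficient is therefore $d^{k-2}\phi(\tau,dz)$ with a Jacobi cusp form $\phi$ of index $L_0$. This is a Jacobi form of index $d^2L_0=mL$.

Finally write $u^2=(uu^\vee)(u/u^\vee)$ and decompose $\lambda$ under $\iota$. This expresses $F_{\lambda,u}$ as a combination of series of the same kind with $F^\sharp=\pm F$. Theorem \ref{thm:AIP} applies to each of them.
\end{proof}

\section{Change of level}

Let $q\nmid L$ be a prime. Every $\tilde\mu\in Y_{Mq}$ has unique factorizations
\[
 \tilde\mu=\mu_1\psi_1=\psi_2\mu_2,\qquad \mu_1,\mu_2\in Y_M,\quad\deg\psi_1=\deg\psi_2=q.
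\]
The two maps $\tilde\mu\mapsto\mu_i$ from $Y_{Mq}$ to $Y_M$ have degree $q+1$. For a unit $u$ on $Y_M$ we denote the pull-backs by $u_i(\tilde\mu):=u(\mu_i)$. For a unit $v$ on $Y_{Mq}$ we denote the norms by $\Nm_iv$.

\begin{lemma}\label{lem:raise}
One has $F_{\lambda,u}^\downarrow=F_{\lambda,u_1}$ and $F_{\lambda,u}^\uparrow=F_{\lambda,u_2}$.
\end{lemma}

\begin{proof}
A diagram $(\nu,\tilde y',\tilde\mu,x)$ of type $(n,r,mLq)$ is the same as a diagram $(\nu,y',\mu_1,x)$ with $\deg y'=qm$, together with a factorization $y'=\psi_1\tilde y'$. There are $q+1$ such factorizations if $y'$ is divisible by $q$, and there is exactly one otherwise. Since $s(x,qy)=q\,s(x,y)$, we obtain
\[
 c_{u_1}(n,r,mLq)=c_u(n,r,qmL)+q\cdot q^{k-2}c_u(n,r/q,mL/q).
\]
By \eqref{eq:updown} this is the first claim. The second follows from Theorem \ref{thm:modular}, because $u_2=((u^\vee)_1)^\vee$.
\end{proof}

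The next lemma is the essential computation. It is a variant of Eichler's commutation relation for theta series (cf.\ \cite{Yo}).

\begin{lemma}\label{lem:lower}
For every unit $v$ on $Y_{Mq}$ one has
\[
 \Tr F_{\lambda,v}=(q+1)\,F_{\lambda,\Nm_1v}+F_{\lambda\circ t_q,\,\Nm_2v}.
\]
\end{lemma}

\begin{proof}
Fix $T=(n,r,mL)>0$. Consider quadruples $(\nu,\tilde\mu,x,y)$, where $\nu:E_1\to E_1'$ lies in $Y_N$, $\tilde\mu:E_2'\to E_2$ lies in $Y_{Mq}$,
\[
 x\in\Hom(E_1,E_2)[1/q],\qquad y\in\tilde\mu\,\Hom(E_1',E_2')[1/q]\,\nu,
\]
and the degree form has the matrix $T$ with respect to $x,y$. The two displayed conditions are preserved by $(x,y)\mapsto(x_U,y_U):=(x,y)U$ for $U\in\Gamma^\circ(L)$, because $Lx=q^{-1}\tilde\mu(\tilde\mu^\vee x\nu^\vee)\nu$.

Let $\Omega$ and $\Lambda$ be the $q$-adic Tate modules of $E_1$ and $E_2$. Let $\Lambda^-\subset\Lambda$ be the image of $\tilde\mu$, which has index $q$. The diagrams of type $T[U]$ correspond to the quadruples with $x_U\Omega\subset\Lambda$ and $y_U\Omega\subset\Lambda^-$. The diagrams of type $T[U\diag(1,q)]$ correspond to the quadruples with $x_U\Omega\subset\Lambda$ and $qy_U\Omega\subset\Lambda^-$. In the second case $s$ is multiplied by $q$, which cancels the factor $q^{2-k}$ in Lemma \ref{lem:trace}. Hence the coefficient of $T$ in $\Tr F_{\lambda,v}$ is
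\begin{equation}\label{eq:weights}
 \sum_{\text{quadruples}}(e_1+e_2)\,\frac{s(x,y)^{k-2}}{|\!\Aut|}\,\lambda\bigl(\{[\nu],v(\tilde\mu)\}\bigr).
\end{equation}
Here we put $X:=\Z_qx+\Z_qy$, let $X^-$ run through its sublattices of index $q$, and define
\[
 e_1:=\sharp\{X^-;\ X\Omega\subset\Lambda,\ X^-\Omega\subset\Lambda^-\},\qquad
 e_2:=\sharp\{X^-;\ X^-\Omega\subset\Lambda,\ qX\Omega\subset\Lambda^-\}.
\]
Let $e$ be the number of sublattices $\Omega^-\subset\Omega$ of index $q$ with $X\Omega^-\subset\Lambda^-$. We claim that
\begin{equation}\label{eq:count}
 e_1+e_2=\begin{cases}e+q+1,&\text{if } X\Omega\subset\Lambda,\\ e,&\text{otherwise.}\end{cases}
\end{equation}

First let $X\Omega\subset\Lambda$. Then $e_2=q+1$. The numbers $e_1$ and $e$ count the lines in the left and in the right kernel of the pairing
\[
 X/qX\times\Omega/q\Omega\to\Lambda/\Lambda^-.
\]
This pairing is given by a $2\times2$ matrix over $\F_q$, so $e_1=e$.

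Now let $X\Omega\not\subset\Lambda$, so that $e_1=0$. If $qX\Omega\not\subset\Lambda^-$, then $e_2=e=0$. Otherwise we have a non-zero pairing $X/qX\times\Omega/q\Omega\to q^{-1}\Lambda^-/\Lambda$. Comparing its two kernels, we see that $e_2$ is the number of $\Omega^-$ with $X\Omega^-\subset\Lambda$. It remains to show that such an $\Omega^-$ satisfies $X\Omega^-\subset\Lambda^-$.

Choose bases with $\Omega=\langle\omega_1,\omega_2\rangle$, $\Omega^-=\langle\omega_1,q\omega_2\rangle$, $\Lambda=\langle l_1,l_2\rangle$ and $\Lambda^-=\langle l_1,ql_2\rangle$. Then every $w\in X$ satisfies
\[
 w\omega_1=a(w)\,l_1+c(w)\,l_2,\qquad w\omega_2=q^{-1}b(w)\,l_1+d(w)\,l_2
\]
with integral linear forms $a,b,c,d$ on $X$, where $b\not\equiv0\bmod q$. The determinant $ad-bc/q$ is a $q$-adic unit times the degree form, and the coefficients $n,r,mL$ of that form are integers. Hence $bc\equiv0\bmod q$ as a polynomial, and so $c\equiv0\bmod q$. This gives $X\Omega^-\subset\Lambda^-$ and proves \eqref{eq:count}.

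We insert \eqref{eq:count} into \eqref{eq:weights}. The condition $X\Omega\subset\Lambda$ says that $\nu,\mu_1,x,y$ form a diagram of type $T$, while $\psi_1$ is arbitrary. So the term $q+1$ contributes $(q+1)\lambda(c_{\Nm_1v}(T))$.

A sublattice $\Omega^-$ corresponds to an isogeny $\chi:E_1^-\to E_1$ of degree $q$, and $\nu$ induces a point $\nu^-\in Y_N$ with source $E_1^-$. The condition $X\Omega^-\subset\Lambda^-$ says that
\[
 \nu^-,\quad\mu_2,\quad\psi_2^{-1}x\chi,\quad\psi_2^{-1}y\chi
\]
form a diagram. It has the type $T$ and the same value of $s$. Conversely, given this diagram, the isogenies $\chi$ and $\psi_2$ are arbitrary. Summation over $\chi$ gives $t_q[\nu^-]$, and summation over $\psi_2$ gives $\Nm_2v(\mu_2)$. So the term $e$ contributes $\lambda(t_q\,c_{\Nm_2v}(T))$.
\end{proof}

We now specify the unit. Regard the discriminant $\Delta$ as a function of lattices, homogeneous of degree $-12$. For $\mu:\C/\Lambda'\to\C/\Lambda$ in $Y_M$, where $\Lambda'\subset\Lambda$, put
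\[
 \delta_M(\mu):=M^6\,\Delta(\Lambda')/\Delta(\Lambda).
\]
The dual of $\mu$ belongs to $\Lambda\subset M^{-1}\Lambda'$, hence $\delta_M^\vee=\delta_M^{-1}$. For a prime $q$ the product expansion of $\Delta$ gives the classical relation
\begin{equation}\label{eq:delta}
 \prod_{[\Lambda:\Lambda^-]=q}\Delta(\Lambda^-)=(-1)^{q-1}q^{-12q}\,\Delta(\Lambda)^{q+1}.
\end{equation}

The main result of this section is

\begin{theorem}\label{thm:maass}
For all $N,M\in\N$ and all $\lambda$ the form $F_{\lambda,\delta_M}$ belongs to the Maaß space $\Scal_k^*(\Sigma_{NM})$. If $\lambda\circ\iota=\lambda$, then $F_{\lambda,\delta_M}=0$.
\end{theorem}

\begin{proof}
Let $u:=\delta_M$ and $f:=F_{\lambda,u}$. For a prime $q\nmid NM$ put $v:=u_1/u_2$. By Lemma \ref{lem:raise} we have $g:=f^\downarrow-f^\uparrow=F_{\lambda,v}$. From $u^\vee=u^{-1}$ we get $v^\vee=v$, and hence $g^\sharp=F_{\lambda\circ\iota,v}$.

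Clearly $\Nm_1u_1=\Nm_2u_2=u^{q+1}$. Both $\Nm_1u_2$ and $\Nm_2u_1$ are the product of the values of $u$ at the $q+1$ points $\Lambda'\cap\Lambda^-\subset\Lambda^-$, where $[\Lambda:\Lambda^-]=q$. Here $\Lambda'\cap\Lambda^-$ runs through the sublattices of index $q$ in $\Lambda'$. If we apply \eqref{eq:delta} to $\Lambda'$ and to $\Lambda$, the constants cancel and the product is again $u^{q+1}$. Therefore $\Nm_1v=\Nm_2v=1$.

Lemma \ref{lem:lower} now gives $\Tr g=\Tr(g^\sharp)=0$. By Corollary \ref{cor:crit} the form $f$ lies in the Maaß space, and in particular $f^\sharp=f$. If $\lambda\circ\iota=\lambda$, then Theorem \ref{thm:modular} gives $f^\sharp=F_{\lambda,u^{-1}}=-f$. Hence $f=0$.
\end{proof}

\section{Rational numbers and units}

For a prime $p$ the two norms of $\delta_p$ are not trivial. This brings the number $p$ into the Fourier coefficients.

\begin{theorem}\label{thm:main}
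Let $k\geq3$ and $N\in\N$. Let $a\in\Q^\times$ have numerator and denominator prime to $N$. Then
\[
 \{Z_N(n,r),a\}=0\quad\text{in }\CH^k(W,1)
\]
for all integers $n,r$ with $4Nn>r^2$.
\end{theorem}

\begin{proof}
We may assume that $a=p$ is a prime with $p\nmid N$. By \eqref{eq:iotaZ} and Lemma \ref{lem:boundary} it suffices to show that
\[
 \phi(\tau,z):=\sum_{n,r}\lambda\bigl(\{Z_N(n,r),p\}\bigr)\,e^{2\pi i(n\tau+rz)}
\]
vanishes for every linear form $\lambda$ on $\Bcal$ with $\lambda\circ\iota=\lambda$. By Theorem \ref{thm:Du} this is a Jacobi cusp form of weight $k$ and index $N$.

Theorem \ref{thm:maass} gives $F_{\lambda,\delta_p}=0$. From \eqref{eq:delta} and $\delta_p^\vee=\delta_p^{-1}$ we get
\[
 \Nm_1\delta_p=\pm p^{-6(p-1)},\qquad\Nm_2\delta_p=\pm p^{6(p-1)}.
\]
Apply Lemma \ref{lem:lower} with $M=1$, $q=p$ and $v=\delta_p$. In view of \eqref{eq:first}, the coefficient of $(n,r,N)$ yields
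\begin{equation}\label{eq:eis}
 \lambda\bigl(\{t_pZ_N(n,r),p\}\bigr)=(p+1)\,\lambda\bigl(\{Z_N(n,r),p\}\bigr).
\end{equation}

The Hecke correspondence sends the divisor $P_{D,r}$ to $P_{p^2D,pr}+\bigl(\frac Dp\bigr)P_{D,r}+pP_{D/p^2,r/p}$ (cf.\ \cite{GKZ}). Index the Heegner cycles by $D$ and $r\bmod 2N$, and take the factor $|D|^{(k-2)/2}$ into account. Then
\[
 p^{k-2}\,t_pZ_{D,r}=Z_{p^2D,pr}+p^{k-2}\Bigl(\frac Dp\Bigr)Z_{D,r}+p^{2k-3}Z_{D/p^2,r/p}.
\]
The right hand side is the formula for the Hecke operator $T_p$ on Jacobi forms \cite[Theorem 4.5]{EZ}. So \eqref{eq:eis} means
\[
 \phi\mid T_p=(p^{k-1}+p^{k-2})\,\phi.
\]
By Skoruppa and Zagier \cite{SZ} every eigenvalue of $T_p$ on Jacobi cusp forms of weight $k$ and index $N$ occurs in $S_{2k-2}(\Gamma_0(N))$. By Deligne's bound its absolute value is at most $2p^{k-3/2}<p^{k-1}+p^{k-2}$. Hence $\phi=0$.
\end{proof}

So far we have used only the sign of the Fricke involution. The Maaß relations themselves give a statement on units.

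Let $K$ be an imaginary quadratic field with discriminant $D$, ring of integers $\Ocal$ and Hilbert class field $H$. Assume that $\Ocal/\fr n\cong\Z/N\Z$ for an ideal $\fr n$. The Heegner point $\nu:\C/\Ocal\to\C/\fr n^{-1}$ and its CM cycle $\zeta:=|D|^{(k-2)/2}[\nu]$ are defined over $H$. The conjugate of $\zeta$ under $\sigma:H\to\C$ is $\zeta^\sigma=(\sigma(\sqrt D)/i)^{k-2}[\nu^\sigma]$.

\begin{theorem}\label{thm:units}
For every unit $\varepsilon$ of the ring of integers of $H$ one has
\[
 \Tr_{H/\Q}\{\zeta,\varepsilon\}:=\sum_{\sigma:H\to\C}\{\zeta^\sigma,\sigma(\varepsilon)\}=0\quad\text{in }\CH^k(W,1).
\]
\end{theorem}

\begin{proof}
Let $\fr p$ be a prime ideal of prime norm $p\nmid ND$. Put $M:=p$, $L:=Np$ and $\fr l:=\fr n\fr p$. For a fractional ideal $\fr t$ put
\[
 \eta(\fr t):=p^6\Delta(\fr t\fr p)/\Delta(\fr t)\in H^\times.
\]
As $\fr t/\fr t\fr l$ is cyclic, there is a basis $x,y$ of $\fr t$ with $\fr t\fr l=\Z Lx+\Z y$ and $\operatorname{Im}(\bar yx)>0$. Let $T_{\fr t}=(n,r,mL)$ be the matrix of the form $|\cdot|^2/\mathrm N\fr t$ in this basis. Its discriminant $D$ is fundamental, so $\gcd(n,r,m)=1$. Moreover $(r+\sqrt D)/2=\bar yx/\mathrm N\fr t$ lies in $\bar{\fr l}$, so $r\bmod2L$ does not depend on $\fr t$. The coefficients of a Jacobi form of index $L$ depend only on the discriminant and on $r\bmod 2L$. By Theorem \ref{thm:maass} and \eqref{eq:maass} it follows that $c_{\delta_p}(T_{\fr t})$ does not depend on $\fr t$.

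We determine the diagrams of type $T_{\fr t}$ with $s>0$. Write their curves as $\C/\Lambda_i$ and $\C/\Lambda_i'$ with $\Lambda_1\subset\Lambda_1'$ and $\Lambda_2'\subset\Lambda_2$. Scale the lattices so that the two maps $E_1\to E_2$ are the multiplications by the numbers $x$ and $y$. Then $\fr t\Lambda_1\subset\Lambda_2$, and the covolumes satisfy $\vol\Lambda_2=\mathrm N\fr t\cdot\vol\Lambda_1$. On the other hand
\[
 \vol(\fr t\Lambda_1)=\mathrm N\fr t\cdot\vol(\Ocal\Lambda_1)\leq\mathrm N\fr t\cdot\vol\Lambda_1.
\]
Hence $\Lambda_1$ is an $\Ocal$-module and $\Lambda_2=\fr t\Lambda_1$. The same argument applied to $\fr t\fr l\Lambda_1'\subset\Lambda_2'$ shows that $\Lambda_1'$ is an $\Ocal$-module and $\Lambda_2'=\fr t\fr l\Lambda_1'$. Since $p\nmid N$, we get $\Lambda_1'=\fr n^{-1}\Lambda_1$ and $\Lambda_2'=\fr p\Lambda_2$.

So there is exactly one such diagram for each ideal class $\Lambda_1=\fr a$. Its automorphism group is $\Ocal^\times$, and $\delta_p(\mu)=\eta(\fr a\fr t)$. The diagrams with $s<0$ are the complex conjugates of these. By the reciprocity law of complex multiplication (cf.\ \cite{La}) we obtain
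\[
 |\Ocal^\times|\cdot c_{\delta_p}(T_{\fr t})=\Tr_{H/\Q}\{\zeta,\eta(\fr t)\}.
\]
Together with Lemma \ref{lem:boundary} this proves the claim for the elliptic units $\eta(\fr t)/\eta(\Ocal)$.

It remains to see that these units, for all $\fr t$ and $\fr p$, generate a subgroup of finite index. Their span in $\Ocal_H^\times\otimes\C$ is stable under the class group. The latter space is the sum of the non-trivial characters $\chi$ of the class group, each occurring once. By Kronecker's limit formula (cf.\ \cite{La}) the sum $\sum_{\fr t}\chi(\fr t)\log|\eta(\fr t)|$ over the ideal classes is a non-zero multiple of $(\bar\chi(\fr p)-1)L'(0,\chi)$. We have $L'(0,\chi)\neq0$, and we can choose $\fr p$ with $\chi(\fr p)\neq1$. Hence every non-trivial character occurs in the span.
\end{proof}

\begin{remarks}
a) Theorem \ref{thm:main} is an arithmetic statement. If $Z_N(n,r)\neq0$ and $t\in\C$ is transcendental, then $\{Z_N(n,r),t\}\neq0$. Indeed this class is defined over $\overline{\Q}(t)$, and its residue at $t=0$ is $Z_N(n,r)$.

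b) For $N=1$ the theorem covers all of $\Q^\times$. For $p\mid N$ Theorem \ref{thm:maass} still holds with $M=p$, but Lemma \ref{lem:lower} requires $p\nmid N$. This is the only reason for the restriction on $a$.

c) For $k=2$ Borcherds' theorem \cite{Bo} can take the place of Theorem \ref{thm:Du}, and the theorem of Manin and Drinfeld that of Lemma \ref{lem:boundary}. The same proofs then apply to Heegner divisors of degree $0$ on $X_0(N)$.
\end{remarks}

\end{document}
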